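# Geometric and homotopical unoriented bordism for compact Lie group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact Lie group. We show that the Pontrjagin–Thom map from the bordism of unoriented $G$-manifolds to homotopical bordism $MO^G_*$ is injective. We construct an explicit left inverse, which is a natural transformation of homology theories. The construction also shows that both theories take their values in free modules over the unoriented bordism ring.

## 1 Introduction

Bordism can be defined by manifolds or by Thom spectra, and Thom [Th] proved that the two definitions agree. In the presence of a compact Lie group $G$ they give different theories: the geometric theory $\mathcal N^G_*$ of Conner and Floyd [CF], and the homotopical theory $MO^G_*$ of tom Dieck [tD1, tD2]. The Pontrjagin–Thom construction still provides a map $\alpha\colon\mathcal N^G_*\to MO^G_*$. It is not surjective in general, because equivariant maps cannot always be made transverse. Tom Dieck [tD2] showed in 1971 that it is injective on coefficients for $G=(\mathbb Z/2)^k$. Whether it is injective for every $G$ has remained open; see the introduction of [Fi].

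More is known for stably complex manifolds. Löffler [Lö] and Comezaña [Co] proved injectivity on coefficients for abelian $G$. The result closest to ours is due to Abouzaid and Bai [AB, Theorem 1.7], who split the complex Pontrjagin–Thom map for finite groups, as a map of homology theories. They perturb sections until the zero sets are modelled on complex varieties, and then resolve singularities. This requires complex normal bundles and finite isotropy groups, and we have neither.

Our main result, Theorem 3.10, is that $\alpha$ has a natural left inverse $\beta$ for every compact Lie group and on all pairs of $G$-spaces. We also obtain that $\mathcal N^G_*(X,A)$ and $MO^G_*(X,A)$ are always free over the bordism ring $\mathcal N_*$. Such structure results were previously obtained by calculation for special classes of groups, starting with [CF, St]. The complex counterpart of freeness is part of the evenness conjecture [Ur], and is false already for finite groups [ASSU]. Since groups of positive dimension are allowed, the theorem also applies to orbifold bordism.

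The plan parallels the comparison of geometric and analytic K-homology by Baum, Oyono-Oyono, Schick and Walter [BOSW]. They exhibit a space as a retract of a manifold, invert the comparison there by Poincaré duality, and retract. They control the outcome by showing that a cycle on a submanifold and its Gysin image differ only by bordism and vector bundle modification. Both ideas have analogues here. For bordism the comparison is not invertible even on a point, so we retract the theory instead of the space. We exhibit $\mathcal N^G_*$ as a retract of a theory built from non-equivariant bordism groups, where Thom's theorem provides the inverse. The main point is that the inclusion of this retract is compatible with vector bundle modification, and therefore extends to $MO^G_*$.

Several tools are borrowed from elsewhere. Real blow-ups were used to simplify isotropy groups by Wasserman [Wa]. Keeping track of the exceptional line bundles follows the divisorialification of Bergh and Rydh [BR], which is also used in [AB]. Our blow-up of a cycle is a real version of the intrinsic blow-up of Kiem, Li and Savvas [KLS]. Our fixed cycle uses the classical Grassmann bundle resolution of a degeneracy locus. The treatment of a single involution goes back to [CF].

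## 2 Equivariant geometric bordism

Throughout, $G$ is a compact Lie group and subgroups are closed. Manifolds are smooth, need not be compact, and may have components of different dimensions. Vector bundles are real, have locally constant rank, and carry invariant metrics. We write $\Gamma=\mathbb Z/2$ and $\Gamma_m=\Gamma^m$.

For a $G$-space $X$, let $\mathcal N^G_*(X)$ be the bordism group of $G$-maps from closed $G$-manifolds to $X$. This is a $\mathbb Z$-graded $G$-homology theory with values in $\mathcal N_*$-modules, and it is invariant under weak $G$-equivalences. For such a theory $h$ we identify $h_*(X,A)$ with the cokernel of the split injection
$$h_*(\mathrm{pt})\to h_*(X\cup\operatorname{Cone}A)$$
given by the cone point. The cone on the empty set is a point.

**2.1 Definition.** For a subgroup $H\subset G$ we write $N$ for its normalizer and $W=N/H$. A *centre of type $H$* in a $G$-manifold $M$ is an open and closed $N$-invariant subset $F\subset M^H$ such that $gF\cap F=\emptyset$ for all $g\notin N$.

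**2.2 Lemma.** *If $F$ is a centre of type $H$, then $G\times_NF\to M$ is a closed embedding. The normal bundle $\nu$ of its image $GF$ satisfies $\nu_x^H=0$ for $x\in F$.*

*Proof.* The map is proper and injective. Let $x\in F$, and suppose that $\xi\in\mathfrak g$ satisfies $\xi x\in T_xF=(T_xM)^H$. The average $\xi_0$ of $\xi$ over $H$ has $\xi_0x=\xi x$, so $\xi\in\mathfrak g^H+\mathfrak g_x$. The centralizer of $H$ and the group $G_x$ are both contained in $N$. Hence $\xi$ lies in the Lie algebra of $N$, and the map is an immersion. Finally, $\nu_x$ is a quotient of $T_xM/(T_xM)^H$. ∎

**2.3 Definition.** The *blow-up* $b\colon\hat M\to M$ along a centre $F$ is the real projective blow-up of $GF$. Thus a tubular neighbourhood $\nu$ of $GF$ is replaced by
$$\lambda=S(\nu)\times_{\pm1}\mathbb R,\qquad b[v,t]=tv .$$
The $G$-manifold $\hat M$ does not depend on the tubular neighbourhood, and $b$ is proper. Components of $GF$ on which $\nu$ has rank zero are deleted.

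The *exceptional hypersurface* is $D=\{t=0\}=\mathbb P(\nu)$. The *exceptional line bundle* $L$ is the $G$-line bundle on $\hat M$ whose sections are the smooth functions vanishing on $D$. It is equivariantly trivial outside $D$. Its restriction to $D$ is the conormal bundle, which the metric identifies with the tautological bundle.

If $M$ has a boundary, an equivariant collar shows that these constructions restrict to the corresponding ones for $\partial M$.

**2.4 Lemma.** *If $F$ is a centre in a closed $G$-manifold $Z$, then*
$$[Z]=[\hat Z]+[G\times_N\mathbb P(\nu|_F\oplus\mathbb R)]\in\mathcal N^G_*(Z),$$
*where the last manifold is mapped to $GF\subset Z$ by the bundle projection.*

*Proof.* Let $Z_0$ be the complement of the open disc bundle of $\nu$. The manifolds $Z_0$, $D(\nu)$ and $D(\lambda)$ all have boundary $S(\nu)$, and their maps to $Z$ agree there. Take the product of $S(\nu)$ with a hexagon, and attach the cylinders on these three manifolds along alternate sides. The result is a null-bordism over $Z$ of the sum of the three pairwise unions. These unions are $Z$, $\hat Z$ and $D(\nu)\cup D(\lambda)=\mathbb P(\nu\oplus\mathbb R)$. The last one maps fibrewise into $D(\nu)$, so its map is homotopic to the projection. ∎

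**2.5 Definition.** Fix a complete real $G$-universe $\mathcal U$, and let $\mathrm{Gr}=\coprod_r\mathrm{Gr}_r(\mathcal U)$. For a $G$-space $X$ we form the $W$-space
$$B_HX=X^H\times\mathrm{Gr}^H .$$
Up to homotopy, a $W$-map from a $W$-manifold $Y$ to $B_HX$ is an $N$-map $Y\to X$ together with an $N$-vector bundle $S$ on $Y$. We define
$$\kappa_H\colon\mathcal N^W_*(B_HX)\to\mathcal N^G_*(X),\qquad[Y]\mapsto[G\times_N\mathbb P(S\oplus\mathbb R)].$$
On the summand belonging to $\mathrm{Gr}_r$, this raises degrees by $r+\dim G/N$.

## 3 Equivariant homotopical bordism

The theory $MO^G_*$ is represented by tom Dieck's Thom spectrum. We extend it from $G$-CW-complexes to all $G$-spaces by CW-approximation. We use it through the theorem of Bröcker and Hook [BH], see also [Sch, Section 6.2]. For every compact Lie group there is a natural isomorphism
$$MO^G_n(X,A)\cong\varinjlim_{V\subset\mathcal U}\ \mathcal N^G_{n+\dim V}\big((X,A)\times(D(V),S(V))\big).\tag{3.1}$$
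The transition maps are given by products with discs, and $\alpha$ is the map from the term $V=0$ to the limit. It is convenient to allow vector bundles in place of representations, as is done for orbifolds in [P2].

**3.2 Definition.** A *cycle* for $X$ is a quadruple $\mathbf M=(M,E,s,f)$, where

1. $M$ is a $G$-manifold without boundary and $E$ is a $G$-vector bundle on $M$;
2. $s$ is a smooth equivariant section of $E$ with compact zero set;
3. $f\colon M\to X$ is a $G$-map.

Its degree is $\dim M-\operatorname{rank}E$. A cycle on which this number varies is the sum of its homogeneous parts. Cycles are added by disjoint union. Equivalence is generated by isomorphism and the following steps.

1. **Restriction.** Replace $M$ by an invariant open neighbourhood of $s^{-1}(0)$.
2. **Bordism.** Two cycles are equivalent if their disjoint union is the boundary of a quadruple of the same kind, in which the manifold may have a boundary.
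3. **Modification.** For a $G$-vector bundle $p\colon Q\to M$, replace $\mathbf M$ by $(Q,\ p^*E\oplus p^*Q,\ (p^*s,\tau),\ fp)$, where $\tau$ is the tautological section.

**3.3 Proposition.** *The group of equivalence classes of cycles is naturally isomorphic to $MO^G_*(X)$, and $\alpha[Z,f]=[Z,0,0,f]$.*

This is a reformulation of (3.1), which we check in Appendix A.

We need one standard property of both theories. Let $K$ be a compact Lie group, and let $X\to X/K$ be a $G$-equivariant principal $K$-bundle. Dividing manifolds, bundles and sections by $K$ gives isomorphisms
$$h^{K\times G}_n(X)\cong h^G_{n-\dim K}(X/K),\qquad h=\mathcal N,\ MO,\tag{3.4}$$
which commute with $\alpha$. The inverse pulls the principal bundle back to a cycle and gives it a smooth structure, which is unique up to isomorphism.

The next lemma takes the place of [BOSW, Theorem 4.1]. It identifies a cycle on a submanifold with its Gysin image on the ambient manifold.

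**3.5 Lemma.** *Let $(M,E_1\oplus E_2,(s_1,s_2),f)$ be a cycle. Suppose that $s_2$ is transverse to zero, with zero set $M_1$. Then the cycle is equivalent to $(M_1,E_1|_{M_1},s_1|_{M_1},f|_{M_1})$.*

*Proof.* The derivative of $s_2$ identifies the normal bundle of $M_1$ with $E_2|_{M_1}$. Restrict to a tubular neighbourhood $U\cong E_2|_{M_1}$, and identify $E_1$ and $E_2$ over $U$ with pull-backs from $M_1$. On $U\times[0,1]$ consider the section and the map
$$(x,e,t)\mapsto\big(s_1(x,te),\ t^{-1}s_2(x,te)\big),\qquad(x,e,t)\mapsto f(x,te).$$
The section extends smoothly to $t=0$, with value $(s_1(x),e)$. Its zero set is the product of the original zero set with $[0,1]$. We have obtained a bordism from the given cycle to the modification of the second cycle along $E_2|_{M_1}$. ∎

We now extend to cycles the two operations that occur in Lemma 2.4.

**3.6 Definition.** Let $\mathbf M=(M,E,s,f)$ be a cycle and $F\subset M$ a centre of type $H$. Write $E|_F=E^H\oplus E^\perp$, and let $E|_{GF}=E_0\oplus E_1$ be the induced splitting of $G$-bundles. By equivariance, $s|_{GF}$ takes values in $E_0$.

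*The fixed cycle.* Let $P$ be the space of pairs $(x,S)$, where $x\in F$ and $S\subset\nu_x$ is an $H$-invariant subspace such that $\nu_x/S\cong E^\perp_x$ as $H$-representations. This is an $N$-invariant union of components of the $H$-fixed set of the Grassmann bundle of $\nu|_F$. Hence it is a $W$-manifold. The projection $\pi\colon P\to F$ is a proper submersion with vertical tangent bundle $\operatorname{Hom}_H(S,\nu/S)$, where $S$ also denotes the tautological $N$-bundle. We put
$$[P]=\big[P,\ \pi^*E^H\oplus\operatorname{Hom}_H(S,\pi^*E^\perp),\ (\pi^*s,0),\ \mathrm{id}\big]\in MO^W_*(P).$$
The map $f\pi$ and the bundle $S$ give a map $P\to B_HX$. Where $S$ has rank $r$, the degree of $[P]$ is
$$\dim F-\operatorname{rank}E^H=\deg\mathbf M-r-\dim G/N .$$

*The blow-up.* Let $\hat E$ be the $G$-vector bundle on $\hat M$ whose sections are those sections of $b^*E$ which take values in $b^*E_0$ along $D$. Then $b^*s$ defines a section $\hat s$ of $\hat E$. Explicitly, extend the splitting $E_0\oplus E_1$ over a tubular neighbourhood. Over $\lambda$ we then have $\hat E=b^*E_0\oplus(L\otimes b^*E_1)$, and in the local frame $t$ of $L$,
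$$\hat s[v,t]=\big(s_0(tv),\ t^{-1}s_1(tv)\big).$$
The zero set of $\hat s$ is a closed subset of $b^{-1}(s^{-1}(0))$, so it is compact. We put $\hat{\mathbf M}=(\hat M,\hat E,\hat s,fb)$.

Both operations commute with restriction, with passage to the boundary of a bordism, and with products by closed manifolds with trivial action. If $E=0$, then $P=F$ and $S=\nu|_F$, so we recover the data of Lemma 2.4. Compatibility with modification is the content of the next lemma, which we prove in Appendix B.

**3.7 Lemma.** *Let $\mathbf M'$ be the modification of $\mathbf M$ along $Q$. Equip it with the centre $F'=(Q|_F)^H$, and mark the associated objects with a prime.*

1. *There is a $W$-embedding $i\colon P\to P'$ over the zero section $F\to F'$ such that $i^*S'\cong S$ and $i_*[P]=[P']$.*
2. *A restriction of $\hat{\mathbf M}'$ is isomorphic, over $M$, to the modification of $\hat{\mathbf M}$ along $\hat Q$. Under this isomorphism $L'$ is the pull-back of $L$.*

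Here $\hat Q$ is formed from $Q$ as $\hat E$ is from $E$.

**3.8 Definition.** A *retraction* for $G$ is a family of degree-preserving homomorphisms $\beta\colon MO^G_*(X)\to\mathcal N^G_*(X)$, natural in $X$, such that $\beta\alpha=\mathrm{id}$ and
$$\beta(y\times z)=\beta(y)\times z$$
for every space $T$ with trivial action and every $z\in\mathcal N_*(T)$.

By naturality a retraction passes to the relative groups, and the product formula holds for relative classes $y$ as well.

**3.9 Proposition.** *Every compact Lie group $G$ has a retraction, and $\mathcal N^G_*(X)$ is a flat $\mathcal N_*$-module for every $G$-space $X$.*

The proof occupies Section 4. We first deduce the main theorem.

**3.10 Theorem.** *Let $G$ be a compact Lie group.*

1. *There is an $\mathcal N_*$-linear natural transformation of $\mathbb Z$-graded $G$-homology theories $\beta\colon MO^G_*\to\mathcal N^G_*$ with $\beta\alpha=\mathrm{id}$. In particular, $\alpha\colon\mathcal N^G_*(X,A)\to MO^G_*(X,A)$ is split injective for every $G$-pair $(X,A)$.*
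2. *For every $G$-pair, $\mathcal N^G_*(X,A)$, $MO^G_*(X,A)$ and the cokernel of $\alpha$ are free graded $\mathcal N_*$-modules.*

*Proof.* Take the retraction of Proposition 3.9. The product formula for $T=\mathrm{pt}$ says that it is $\mathcal N_*$-linear. The formula for the fundamental class of $T=S^1$ shows that it commutes with suspension. The boundary map of a pair is induced by the collapse $X\cup\operatorname{Cone}A\to S^1\wedge A_+$, followed by the inverse of suspension. This proves (1).

The ring $\mathcal N_*$ is a connected graded $\mathbb F_2$-algebra, so a flat graded module $R$ which is bounded below is free. Indeed, lifting a basis of $\mathbb F_2\otimes_{\mathcal N_*}R$ gives a surjection from a free module, by the graded Nakayama lemma. By flatness its kernel has no indecomposables, and so it vanishes. Thus $\mathcal N^G_*(X)$ is free, and so are its direct summands. This includes all relative groups.

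Choose a sequence $0=V_0\subset V_1\subset\cdots$ exhausting $\mathcal U$, and let $R_k$ be the term of (3.1) belonging to $V_k$. The map from $R_k$ to the limit is the map $\alpha$ for the pair $(X,A)\times(D(V_k),S(V_k))$. It is split injective by (1). Hence each $R_k\to R_{k+1}$ is split injective, and its cokernel is free, being a summand of $R_{k+1}$. The limit is the direct sum of $R_0$ and these cokernels. ∎

The theorem says that one consequence of transversality survives, although transversality itself does not.

**3.11 Corollary.** *Let $M$ be a closed $G$-manifold, and let $Y'\subset Y$ be a properly embedded invariant submanifold of a $G$-manifold, both without boundary. If two $G$-homotopic smooth $G$-maps $g_0,g_1\colon M\to Y$ are transverse to $Y'$, then $g_0^{-1}(Y')$ and $g_1^{-1}(Y')$ are $G$-bordant over $M$.*

*Proof.* Pull back a tubular neighbourhood of $Y'$, with its tautological section, along a smooth $G$-homotopy. This is a bordism of cycles for $M$. By Lemma 3.5 its ends represent the classes $\alpha[g_j^{-1}(Y')]$, and $\alpha$ is injective. ∎

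For an orbi-CW-complex $\mathcal X$, Pardon [P2] considers the orbifold bordism group $\Omega_*(\mathcal X)$ and the derived orbifold bordism group $\Omega^{\mathrm{der}}_*(\mathcal X)$. They are defined like $\mathcal N^G_*(X)$ and as in Definition 3.2, using orbifolds with representable maps to $\mathcal X$.

**3.12 Corollary.** *The map $\Omega_*(\mathcal X)\to\Omega^{\mathrm{der}}_*(\mathcal X)$ is injective, and $\Omega_*(\mathcal X)$ is a free $\mathcal N_*$-module.*

*Proof.* Both groups are direct limits over the finite subcomplexes. Injectivity and flatness pass to direct limits, and $\Omega_*(\mathcal X)$ is bounded below, so we may assume that $\mathcal X$ is finite. By [P1, Corollary 1.2] it is then the quotient stack of a $U(n)$-space $X$. Pulling back the principal bundle $X\to\mathcal X$, as in (3.4), identifies the map in question with
$$\alpha\colon\mathcal N^{U(n)}_{*+n^2}(X)\to MO^{U(n)}_{*+n^2}(X).\qquad∎$$

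## 4 Normalization of cycles by blowing up

In this section we prove Proposition 3.9. We first treat the groups $\Gamma_m$. We then reduce the general case to these groups by blowing up a cycle until nothing is left of it.

**4.1 Lemma.** *Proposition 3.9 holds for $G=\Gamma_m$. The retractions $\beta_m$ can be chosen such that*
$$\beta_m(y\times\Gamma)=\beta_{m-1}(y)\times\Gamma\in\mathcal N^{\Gamma_m}_*(X'\times\Gamma)$$
*for all $\Gamma_{m-1}$-spaces $X'$ and all $y\in MO^{\Gamma_{m-1}}_*(X')$. Here the last factor of $\Gamma_m$ acts on $\Gamma$ by translation.*

*Proof.* For $m=0$ the map $\alpha$ is an isomorphism by Thom's theorem, and $\mathcal N_*(X)\cong\mathcal N_*\otimes H_*(X;\mathbb F_2)$ is free [CF]. We put $\beta_0=\alpha^{-1}$.

Let $m>0$, and let $H$ be the last factor of $\Gamma_m$, so that $W=\Gamma_{m-1}$. In every $\Gamma_m$-manifold $M$, the whole of $M^H$ is a centre. By Lemma 3.7(1), the fixed cycle defines natural maps
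$$\phi\colon h^{\Gamma_m}_*(X)\to h^{\Gamma_{m-1}}_*(B_HX),\qquad h=\mathcal N,\ MO,$$
which commute with $\alpha$.

Let $\mathcal E$ be the universal space for the family of subgroups not containing $H$. The projection $(X,X^H)\times\mathcal E\to(X,X^H)$ induces a weak equivalence of mapping cones. Indeed, for a subgroup containing $H$ the fixed sets of both cones are contractible, and for any other subgroup the fixed set of $\mathcal E$ is contractible. Write $X_{\mathrm{fr}}$ for the pair $((X,X^H)\times\mathcal E)/H$. Using (3.4) we get natural maps
$$q\colon h^{\Gamma_m}_*(X)\to h^{\Gamma_m}_*(X,X^H)\cong h^{\Gamma_{m-1}}_*(X_{\mathrm{fr}}),$$
which also commute with $\alpha$.

The group $\mathcal N^{\Gamma_{m-1}}_*(X_{\mathrm{fr}})$ is the bordism group of maps $(Y,\partial Y)\to(X,X^H)$, where $Y$ is a compact $\Gamma_m$-manifold on which $H$ acts freely. Attach to $Y$ the interval bundle $\partial Y\times_H[-1,1]$, which is the mapping cylinder of $\partial Y\to\partial Y/H$. The map to $X$ is $H$-invariant on $\partial Y$, so it extends to be constant on the intervals. The same attachment can be made along the additional boundary part of a relative bordism. We obtain a natural homomorphism
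$$c\colon\mathcal N^{\Gamma_{m-1}}_*(X_{\mathrm{fr}})\to\mathcal N^{\Gamma_m}_*(X).$$

Let $f\colon Z\to X$ be a map from a closed $\Gamma_m$-manifold. After a homotopy, $f$ is constant on the fibres of a disc bundle $D(\nu)$ around $Z^H$. Then $q[Z]$ is represented by the complement of the open disc bundle. The group $H$ acts antipodally on $S(\nu)$, so $cq[Z]=[\hat Z]$. Lemma 2.4 therefore says that
$$cq+\kappa_H\phi=\mathrm{id}\quad\text{on }\mathcal N^{\Gamma_m}_*(X).$$

The four maps commute with products by classes in $\mathcal N_*(T)$. So by induction $\mathcal N^{\Gamma_m}_*(X)$ is a retract of a flat module, and
$$\beta_m=c\,\beta_{m-1}\,q+\kappa_H\,\beta_{m-1}\,\phi$$
is a retraction. It preserves degrees, because the shifts of $\phi$ and $\kappa_H$ cancel on the summand belonging to each $\mathrm{Gr}_r$.

If $X=X'\times\Gamma$, then $X^H=\emptyset$ and the second term vanishes. In this case $X_{\mathrm{fr}}\to X'$ is a weak equivalence, $q$ is division by $H$, and $c$ is the product with $\Gamma$. This gives the stated formula. ∎

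The formula allows us to let $m$ tend to infinity. For a compact Lie group $W$, let $\mathcal E_m$ be the universal space for the family of subgroups of $W\times\Gamma_m$ which meet both $W$ and $\Gamma_m$ trivially. For a $W$-space $Y$, on which $\Gamma_m$ acts trivially, put
$$\overline h{}^W_*(Y)=\varinjlim_m\ h^{W\times\Gamma_m}_*(Y\times\mathcal E_m),\qquad h=\mathcal N,\ MO .$$
The transition map is the product with $\Gamma$, followed by the equivariant map $\mathcal E_m\times\Gamma\to\mathcal E_{m+1}$, which is unique up to homotopy. Dividing by the free action of $\Gamma_m$ and projecting to $Y$ defines
$$\delta\colon\overline{\mathcal N}{}^W_*(Y)\to\mathcal N^W_*(Y).$$

**4.2 Lemma.** *The module $\overline{\mathcal N}{}^W_*(Y)$ is flat. The map $\alpha\colon\overline{\mathcal N}{}^W_*(Y)\to\overline{MO}{}^W_*(Y)$ has a natural degree-preserving left inverse $\bar\beta$, which satisfies the product formula of Definition 3.8.*

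*Proof.* The group $W$ acts freely on $\mathcal E_m$. By (3.4), the $m$-th term of the limit is $h^{\Gamma_m}_{*-\dim W}(Y\times_W\mathcal E_m)$. In this description the transition map is still the product with $\Gamma$, followed by a map of spaces. By Lemma 4.1 the $\beta_m$ commute with the transition maps, and we let $\bar\beta$ be their limit. A direct limit of flat modules is flat. ∎

We now return to an arbitrary $G$. The *size* of a subgroup $H$ is the pair $(\dim H,\#\pi_0H)$. Sizes lie in the set $\Sigma=\mathbb N_0\times\mathbb N$, which we well-order lexicographically. A proper subgroup of $H$ has smaller size than $H$. We also fix an enumeration $\Sigma=\{d(1),d(2),\dots\}$, unrelated to the order.

**4.3 Definition.** A *marking* of a cycle is a family $(L_d)_{d\in\Sigma}$ of $G$-line bundles on $M$, all but finitely many of which are the trivial bundle $M\times\mathbb R$. The *reduced isotropy group* of $x\in M$ is
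$$R_x=\{g\in G_x\mid g\text{ acts trivially on }(L_d)_x\text{ for all }d\}.$$
Suppose that $L_{d(i)}$ is trivial for $i>m$. Let $M^{(m)}\to M$ be the fibre product of the unit sphere bundles of $L_{d(1)},\dots,L_{d(m)}$. This is a $G$-equivariant principal $\Gamma_m$-bundle, and $M^{(m+1)}=M^{(m)}\times\Gamma$. The group $R_x$ is the isotropy group in $G$ of any point of $M^{(m)}$ above $x$.

After restriction to a relatively compact neighbourhood of the zero set, $M^{(m)}$ has finitely many orbit types. We may therefore always assume that the $R_x$ fall into finitely many conjugacy classes.

Call a marked cycle *ready for $d$* if all $R_x$ have size at most $d$, and $L_e$ is trivial for all $e\le d$. In that case, for $H$ of size $d$, put
$$F_H=\{x\mid R_x=H\}=\{x\in M^H\mid H\text{ acts trivially on all }(L_e)_x\}.$$
The two descriptions agree because $H$ cannot be a proper subgroup of any $R_x$. The second shows that $F_H$ is open and closed in $M^H$. The first shows that $gF_H=F_{gHg^{-1}}$, and that this is disjoint from $F_H$ unless $g\in N$. So $F_H$ is a centre. The closed submanifolds $GF_H$ belonging to different conjugacy classes are disjoint, and only finitely many are non-empty.

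Fix a representative $H$ of each conjugacy class of subgroups of $G$.

**4.4 Definition.** Let $\mathbf M$ be a marked cycle which is ready for $d$. The *round of size $d$* consists of two steps.

1. For each representative $H$ of size $d$, form the fixed cycle $[P]$ of $F_H$. For large $m$, pull it back to the covering $P^{(m)}=P\times_MM^{(m)}$. On $P^{(m)}$ the group $H$ acts trivially, while $W$ and $\Gamma_m$ each act freely. So there is a map $P^{(m)}\to B_HX\times\mathcal E_m$, well defined up to homotopy. We *record* the resulting class in $\overline{MO}{}^W_*(B_HX)$. It does not depend on $m$.
2. Blow up $\mathbf M$ along all these centres. Pull back the bundles $L_e$ for $e\neq d$, and let $L_d$ be the line bundle of the whole exceptional hypersurface.

A *normalization* of a cycle starts with the trivial marking, performs finitely many rounds of strictly decreasing sizes, and ends with the empty cycle. Restrictions are allowed before and after each round.

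**4.5 Lemma.** *Every cycle, and every bordism of cycles, has a normalization.*

*Proof.* We claim that after the round of size $d$ all reduced isotropy groups have size less than $d$. Outside the exceptional hypersurface they have not changed, and the points where they had size $d$ have been removed. A point of the exceptional hypersurface is, up to translation, a line $\mathbb Rv\subset\nu_x$ with $x\in F_H$. The fibre of $L_d$ at this point is the line itself. Its reduced isotropy group is therefore $\{h\in H\mid hv=v\}$, which is a proper subgroup of $H$ by Lemma 2.2. This proves the claim.

Now restrict so that only finitely many sizes occur, perform the round of the largest one, and repeat. The sizes decrease strictly. Since $\Sigma$ is well-ordered, the manifold is empty after finitely many rounds. ∎

For a representative $H$, let $\phi_H(\mathbf M)$ be the class recorded for $H$ in a normalization of $\mathbf M$. It is zero if no round of the size of $H$ occurs. For a given cycle, only finitely many of these classes are non-zero.

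**4.6 Lemma.** *This defines natural homomorphisms*
$$\phi_H\colon h^G_*(X)\to\overline h{}^W_*(B_HX),\qquad h=\mathcal N,\ MO .$$
*They commute with $\alpha$ and with products by classes in $\mathcal N_*(T)$.*

*Proof.* A round in which all centres are empty changes nothing and records zero. By inserting such rounds we can arrange that two normalizations of a cycle use the same sizes. Rounds commute with restriction, so the two then agree at every stage near the zero sets, and they record the same classes. Hence $\phi_H(\mathbf M)$ is independent of the normalization. The same argument shows that it is additive and invariant under restriction.

A normalization of a bordism restricts to a normalization of its boundary, and its fixed cycles are bordisms between those of the two ends. So $\phi_H$ is invariant under bordism.

For modification, let $\mathbf M$ be a marked cycle which is ready for $d$. Let $\mathbf M'$ be its modification along $Q$, with the pulled back marking. The reduced isotropy group of $u\in Q_x$ is the stabilizer of $u$ in $R_x$. Hence $\mathbf M'$ is ready for $d$, and its centres are $F'_H=(Q|_{F_H})^H$.

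By Lemma 3.7(1) we have $i_*[P]=[P']$ in $MO^W_*(P')$. The covering $P'^{(m)}$, the bundle $S'$ and the map to $X$ restrict along $i$ to the corresponding data on $P$. Pulling the equation back to $P'^{(m)}$ by (3.4), we see that the two rounds record the same classes. By Lemma 3.7(2), the marked cycle obtained from $\mathbf M'$ is, after restriction, a modification of the one obtained from $\mathbf M$, again with the pulled back marking. By induction on the rounds, a normalization of a cycle gives a normalization of any modification with the same recorded classes.

This defines $\phi_H$ for $h=MO$. If we start with a closed manifold or a compact bordism and with $E=0$, all manifolds that arise are compact and carry the zero bundle. This defines $\phi_H$ for $h=\mathcal N$, compatibly with $\alpha$. The map to $X$ is only carried along, which gives naturality. Finally, each round commutes with products by closed manifolds with trivial action. ∎

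*Proof of Proposition 3.9.* Let $Z\to X$ be a map from a closed $G$-manifold, and normalize it. By Lemma 2.4, each round changes the class in $\mathcal N^G_*(X)$ by the sum of the terms $\kappa_H\delta\phi_H[Z]$, taken over the representatives $H$ of that size. The last manifold is empty. Therefore
$$\sum_H\kappa_H\,\delta\,\phi_H=\mathrm{id}\quad\text{on }\mathcal N^G_*(X).$$
Thus $\mathcal N^G_*(X)$ is a retract of the $\mathcal N_*$-module $\bigoplus_H\overline{\mathcal N}{}^W_*(B_HX)$, which is flat by Lemma 4.2. We define
$$\beta=\sum_H\kappa_H\,\delta\,\bar\beta\,\phi_H\colon\ MO^G_*(X)\to\mathcal N^G_*(X).$$
The sum is finite on each class. Every factor is natural and satisfies the product formula. The degree shifts in Definitions 2.5 and 3.6 cancel, because the natural maps $\bar\beta$ and $\delta$ respect the decomposition of $B_HX$ according to $r$. Finally, Lemmas 4.6 and 4.2 give
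$$\beta\alpha=\sum_H\kappa_H\,\delta\,\bar\beta\,\alpha\,\phi_H=\sum_H\kappa_H\,\delta\,\phi_H=\mathrm{id}.$$
This proves the proposition, and with it Theorem 3.10. ∎

## Appendix A. The cycle picture of homotopical bordism

*Proof of Proposition 3.3.* In (3.1) we may replace $(D(V),S(V))$ by $(V,V\setminus0)$. A class is then represented by a compact $G$-manifold $M$ and a map $(f,s)\colon M\to X\times V$, with $s$ smooth and nowhere zero on $\partial M$. We send it to the cycle $(M\setminus\partial M,V,s,f)$. A relative bordism gives a bordism of cycles once its additional boundary part is deleted. The product with a disc gives a restriction of the modification along a trivial bundle. So this map is well defined on the limit.

Conversely, let $(M,E,s,f)$ be a cycle. After restriction, there is an equivariant isometric embedding $E\subset M\times V$ with $V\subset\mathcal U$. Modify along the orthogonal complement of $E$. The section becomes a map to $V$ with compact zero set. Choose a compact invariant submanifold of codimension zero which contains the zero set in its interior. It represents a class in $\mathcal N^G_*(X\times(V,V\setminus0))$, which by excision is independent of the choice of submanifold and of the restriction.

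Enlarging $V$ corresponds to the transition map in (3.1). Two embeddings of $E$ become homotopic through isometric embeddings when $V$ is large, and a homotopy gives a relative bordism. So the class in the limit depends only on the cycle. The construction applies equally to bordisms. It is invariant under modification along $Q$, because an embedding of $E\oplus Q$ can be used for both cycles and gives the same result. The two maps are inverse to each other by construction, and for $V=0$ we get the formula for $\alpha$. ∎

## Appendix B. Proof of Lemma 3.7

The set $F'$ is the preimage of $F$ in the $H$-fixed set of $M'=Q$, so it is a centre. As in Definition 3.6, we write $Q|_F=Q^H\oplus Q^\perp$ and $Q|_{GF}=Q_0\oplus Q_1$. Then $F'=Q^H$ and $GF'=Q_0$. We omit pull-backs from the notation.

*Proof of (1).* Along the zero section $F\subset F'$, the normal bundle of $GF'$ is $\nu\oplus Q^\perp$. Since $F'\to F$ is an $N$-vector bundle, this identification extends over $F'$. So $P'$ consists of the triples $(x,u,S)$ with $x\in F$, $u\in Q^H_x$, and $S\subset\nu_x\oplus Q_x^\perp$ an $H$-invariant subspace whose quotient is isomorphic to $E_x^\perp\oplus Q_x^\perp$. The cycle $[P']$ has the bundle
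$$\big(E^H\oplus\operatorname{Hom}_H(S,E^\perp)\big)\oplus\big(Q^H\oplus\operatorname{Hom}_H(S,Q^\perp)\big)$$
and the section $((s,0),(u,0))$.

Let $\rho\colon S\to Q^\perp$ be the projection. We deform the last component of the section linearly from $0$ to $\rho$. The zero set stays within the compact set $\{s=0,\ u=0\}$, so this deformation is a bordism.

The section $(u,\rho)$ vanishes exactly when $u=0$ and $S\subset\nu_x$. For such $S$, the condition on the quotient is equivalent to $\nu_x/S\cong E^\perp_x$, by cancellation of representations. So the zero set is $P$, and this defines $i$. At a point of $P$, the tangent space of the fibre of $P'\to F$ is
$$Q^H_x\oplus\operatorname{Hom}_H(S,\nu_x/S)\oplus\operatorname{Hom}_H(S,Q^\perp_x).$$
On it, the derivative of $(u,\rho)$ is the projection onto the first and third summands. Thus $(u,\rho)$ is transverse to zero, and Lemma 3.5 gives $[P']=i_*[P]$. The tautological bundle restricts to the tautological bundle. ∎

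*Proof of (2).* Over $M\setminus GF$ neither blow-up changes anything. Choose a tubular neighbourhood $\nu\subset M$ of $GF$, and identify $E$ and $Q$ over it with pull-backs from $GF$. The part of $M'$ over $\nu$ is the total space of $\nu\oplus Q_0\oplus Q_1$. The corresponding part of $\hat M'$ consists of the triples $(\ell,w,u_0)$, where $\ell$ is a line in a fibre of $\nu\oplus Q_1$, $w\in\ell$, and $u_0$ lies in the fibre of $Q_0$ over the same point.

The triples with $\ell\subset Q_1$ form a closed invariant subset of $\hat M'$. Let $U$ be its complement. At a triple outside $U$, write $w=tu_1$ with a unit vector $u_1\in\ell$. The $Q_1$-component of the tautological section is $tu_1$, so that of the blown-up section is $u_1\neq0$. Hence $U$ contains the zero set, and we may restrict to it.

A point of $\hat Q$ over $\lambda$ is a class
$$[v,t,u_0,u_1]=[-v,-t,u_0,-u_1],\qquad|v|=1,$$
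and its image in $Q$ is $(tv,u_0,tu_1)$. We send it to
$$\big(\mathbb R(v,u_1),\ t(v,u_1),\ u_0\big)\in U .$$
A line not contained in $Q_1$ is spanned by a vector $(v,u_1)$ with $|v|=1$. This vector is unique up to sign and depends smoothly on the line. Our map therefore extends the identity over $M\setminus GF$ to a $G$-diffeomorphism $\hat Q\to U$ over $M$.

Under this diffeomorphism $D'\cap U$ is the preimage of $D$, both being defined by the coordinate $t$. So $L'$ is the pull-back of $L$. Along $D'$, the subbundle which defines the blown-up bundle is the pull-back of $E_0\oplus Q_0$. So the blown-up bundle is the pull-back of $\hat E\oplus\hat Q$. The blown-up section agrees with $(\hat s,\tau)$ on the dense complement of $D'$, and hence everywhere. ∎
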